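\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lee}{\preccurlyeq}
\newcommand{\CE}{\mathrm{CE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Convergence Rate and Limit Shape of the Truncated Modular Bootstrap:\\ The $E_8$ and Leech Cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We analyze the Laguerre truncation by which the spinless modular bootstrap and the Cohn--Elkies sphere packing bound are computed, in dimensions $8$ and $24$. With $4N$ Laguerre functions, both bounds exceed their limits by $\exp(-(4\sqrt\pi+o(1))\sqrt N)$. We also determine the limit shape of the truncated spectrum. It has $N+o(N)$ states. The lowest fraction $2/\pi$ of them reproduces the lattice, and the others follow an arc of a cycloid. For these two dimensions, this establishes the transition at $2/\pi$ conjectured by Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini, and explains it: the transition occurs where the oscillation of the magic function exceeds the bandwidth of the Laguerre space. No assumption on the pattern of roots is needed.
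\end{abstract}

\section{Introduction}
The linear programming bound of Cohn and Elkies \cite{CE} turns sign conditions on a function and its Fourier transform into an upper bound for the density of sphere packings in $\R^d$. Hartman, Maz\'a\v c and Rastelli \cite{HMR} identified the companion problem for $-1$ eigenfunctions with the spinless $\mathrm U(1)^c$ modular bootstrap, where $c=d/2$. In practice, both problems are solved by a spectral method: one expands the unknown function in $4N$ Laguerre functions and optimizes the coefficients. Three questions then arise: 1) How fast does the bound converge as $N\to\infty$? 2) Do the optimized functions converge? 3) Where do their roots lie, and how many of these roots approximate the untruncated spectrum?

Much numerical evidence is available. Cohn and Kumar \cite{CK} used a polynomial of degree $803$ to come within a factor $1+1.65\times10^{-30}$ of the density of the Leech lattice. Cohn and Miller \cite{CM} found that forcing all roots to lie at lattice lengths eventually fails, and that moving the last third of them outwards works well. They also pointed out that the convergence of the optimized functions was unproved. Afkhami-Jeddi, Hartman and Tajdini \cite{AHT} reached thousands of derivatives in the Virasoro bootstrap and noticed that the truncated spectra are nearly self-similar.

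For the present problem, Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini \cite{ACHLT} computed spectra $\Delta_1<\dots<\Delta_N$ and conjectured a limit law for $\Delta_n/N$ with $n/N$ held fixed. Their law changes abruptly from linear to nonlinear at $n\sim(2/\pi)N$, a transition for which they had no analytic explanation.

On the theoretical side, the untruncated problems were solved in dimension $8$ by Viazovska \cite{V} and in dimension $24$ by Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV1}. The latter authors also proved an interpolation formula in both dimensions \cite{CKMRV2}. Polynomials of low degree in high dimensions were treated in \cite{CDG}. However, for a fixed dimension and growing degree, we know of no earlier proof of a sharp convergence rate or of a limit law for the roots.

In this paper we answer the three questions for $c=4$ and $c=12$.

First, the truncation error of both bounds is $\exp(-(4\sqrt\pi+o(1))\sqrt N)$, and the optimal bootstrap functions converge uniformly to the magic $-1$ eigenfunction (Theorem~\ref{thm:rate}).

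Second, $\Delta_n/N$ converges whenever $n/N\to\alpha\in(0,1)$. The limit is $\alpha$ for $\alpha\le2/\pi$, and is given by a cycloid for larger $\alpha$ (Theorem~\ref{thm:shape}). Below the transition, the individual scaling dimensions and degeneracies agree with those of the lattice up to root-exponentially small errors.

Finally, the limit shape gives a lower bound for the local density of states of \emph{every} finite solution of the truncated crossing equations whose gap is at least that of the lattice. In particular, such a solution needs $N-o(N)$ states.

The conjecture of \cite{ACHLT} is not confined to $c=4$ and $c=12$. We do not prove it for other central charges, and we do not locate the very last state.

The paper proceeds as follows. Section~\ref{sec:pre} collects the facts we need about Laguerre functions and magic functions. Section~\ref{sec:idea} describes the mechanism informally. Section~\ref{sec:main} states the main results and proves the upper bound for the error. Section~\ref{sec:est} estimates the optimal functions and the spectra, and completes the proofs. Section~\ref{sec:num} compares the results with published computations, and Section~\ref{sec:end} concludes. Three longer proofs are placed in the appendices.

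\section{Preliminaries}\label{sec:pre}
Throughout, $(d,c,n_0)$ is $(8,4,1)$ or $(24,12,2)$, and $\widehat f(y)=\int_{\R^d}f(x)e^{-2\pi ix\cdot y}dx$. We regard a radial function as a function of $s=|x|^2/2$, and primes denote derivatives in $s$. We write
\[
r=\sqrt{2s},\qquad r_n=\sqrt{2n},\qquad J_n=[n-\tfrac12,n+\tfrac12).
\]
The letter $C$ denotes positive constants that may depend on fixed parameters, but not on $N$, $n$, $j$ or $s$. The truncation order $N$ is always large. We write $A\lee B$ if $A\le e^{o(\sqrt N)}B$, uniformly in the other variables.

\subsection{Laguerre functions}
Let $\ell_j(s)=L_j^{(c-1)}(4\pi s)e^{-2\pi s}$. Then $\widehat\ell_j=(-1)^j\ell_j$, and
\begin{equation}\label{gen}
\sum_{j\ge0}\ell_j(s)w^j=(1-w)^{-c}\exp\Bigl(-2\pi s\,\frac{1+w}{1-w}\Bigr),\qquad |w|<1.
\end{equation}
Recall that $|L_j^{(a)}(t)|e^{-t/2}\le L_j^{(a)}(0)$ for $a,t\ge0$, and that $(L_j^{(a)})'=-L_{j-1}^{(a+1)}$. These facts and Cauchy's estimate for \eqref{gen} on $|w|=1/3$ give
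\begin{equation}\label{lag}
|\ell_j^{(k)}(s)|\le C_k\min\{(1+j)^{c-1+k},\,3^je^{-\pi s}\},\qquad s\ge0.
\end{equation}
Every radial Schwartz function has an expansion $f=\sum_jf_j\ell_j$ with rapidly decreasing coefficients. We put $\Pi_mf=\sum_{j\le m}f_j\ell_j$.

We also use the Landau--Kolmogorov inequality. If $|f|\le A$ and $|f^{(k)}|\le B$ on an interval of length one, then on that interval
\begin{equation}\label{LK}
|f^{(i)}|\le C_k\bigl(A+A^{1-i/k}B^{i/k}\bigr),\qquad 0\le i\le k.
\end{equation}

\subsection{The lattices and the magic functions}
Let $\theta_n$ be the number of vectors of squared length $2n$ in $E_8$ or in the Leech lattice. Then $1\le\theta_n\le Cn^c$ for $n\ge n_0$. Put $\nu=\sum_{n\ge n_0}\theta_n\delta_n$. Poisson summation gives
\begin{equation}\label{poisson}
f(0)+\int f\,d\nu=0
\end{equation}
for every radial Schwartz function with $\widehat f=-f$.

By \cite{V,CKMRV1}, there is a real radial Schwartz function $h$ with $h(0)=\widehat h(0)=1$, $\widehat h\ge0$, and $h\le0$ on $[n_0,\infty)$. For $s>n_0$ it satisfies
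\[
h=-\sin^2(\pi s)\int_0^\infty(\psi_1+\psi_2)e^{-2\pi st}dt,\qquad
\widehat h=\sin^2(\pi s)\int_0^\infty(\psi_1-\psi_2)e^{-2\pi st}dt .
\]
Here $\psi_1(t)>0$ and $\psi_2(t)$ are continuous. As $t\to0$, we have $\psi_1\sim C_1t^{c-2}e^{-\pi/t}$ and $\psi_2=O(t^{c-2}e^{-2\pi/t})$. As $t\to\infty$, we have $\psi_1\sim C_2e^{2\pi n_0t}$ and $\psi_2=O(e^{2\pi n_0t})$.

The magic $-1$ eigenfunction is $b=\widehat h-h$. It satisfies $b(0)=b(n_0)=0$, $b'(n_0)>0$, and
\[
b(s)=\sin^2(\pi s)\beta(s),\qquad \beta(s)=2\int_0^\infty\psi_1(t)e^{-2\pi st}dt\qquad(s>n_0).
\]
The minimum of $\pi/t+2\pi st$ over $t>0$ is $2\pi r$. Hence Laplace's method gives
\begin{equation}\label{decay}
|h(s)|+|\widehat h(s)|\le C_ae^{-ar}\quad(a<2\pi),\qquad
\beta(s)\ge C^{-1}s^{-C}e^{-2\pi r}\quad(s>n_0).
\end{equation}
The ratios $|\beta'|/\beta$ and $\beta''/\beta$ decrease in $s$, since $\beta$ is the Laplace transform of a positive function. They are therefore bounded on $[n_0+\frac12,\infty)$.

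\subsection{Fourier interpolation}
Theorems 1.7 and 1.9 of \cite{CKMRV2} state that the values and first derivatives of $f$ and $\widehat f$ at the integers $n\ge n_0$ define an isomorphism from radial Schwartz functions onto quadruples of rapidly decreasing sequences, and that its inverse is an interpolation series. Taking $-1$ parts, we obtain radial Schwartz $-1$ eigenfunctions $A_n,B_n$ such that
\begin{equation}\label{interp}
f=\sum_{n\ge n_0}\bigl(f(n)A_n+f'(n)B_n\bigr)
\end{equation}
for every radial Schwartz $f$ with $\widehat f=-f$. Moreover, $A_n(k)=\delta_{nk}$ and $A_n'(k)=0$ for integers $k\ge n_0$. The inverse map is continuous by the open mapping theorem, so each Schwartz seminorm of $A_n$ and $B_n$ is $O(n^C)$.

We need to know that these functions decay beyond their own node.

\begin{lemma}\label{lem:basis}
For $n\ge n_0$ and $s\ge0$,
\[
|A_n(s)|+|B_n(s)|\le Cn^Ce^{-\pi(r-r_n)_+}.
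\]
\end{lemma}
The proof is given in Appendix~\ref{app:A}. For the one-dimensional formula of Radchenko and Viazovska \cite{RV}, exponential decay of the basis was proved in \cite{RS}, and precise estimates appear in \cite{BBRSS}.

\section{An intuitive picture of the results}\label{sec:idea}
This section is heuristic and is not used in the proofs.

Let $\xi$ denote the frequency dual to the radius $r$. The function $\ell_j$ is concentrated near the circle $r^2+\xi^2=2j/\pi$. The first $4N$ Laguerre functions therefore resolve the disc $r^2+\xi^2\le8N/\pi$.

The factor $\sin^2(\pi r^2/2)$ in the magic function oscillates with frequency $\xi=r$. This diagonal leaves the disc at $r^2=4N/\pi$, that is, at $s=2N/\pi$. A polynomial can imitate the magic function up to this point and no further. The size of the magic function there is
\[
e^{-2\pi r}=e^{-4\sqrt{\pi N}},
\]
and this is the truncation error.

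Beyond this point, the largest available frequency is $\sqrt{8N/\pi-r^2}$. A nonnegative function with this frequency has $\omega(s/N)$ double roots per unit of $s$, where
\[
\omega(x)=\sqrt{\frac4{\pi x}-1}\quad(0<x\le4/\pi),\qquad \omega(x)=0\quad(x>4/\pi).
\]
We therefore expect the density of states to be
\begin{equation}\label{rho}
\varrho(x)=\min\{1,\omega(x)\},\qquad x=s/N .
\end{equation}
Its total mass is $2/\pi+(1-2/\pi)=1$, in agreement with the $N$ states seen numerically.

\section{Main results: convergence rate and limit shape}\label{sec:main}
We first define the truncated problems and state the two theorems. We then prove two approximation lemmas and deduce the upper bound for the error.

\subsection{Definition of the truncated problems}
Let $V_N$ be the real span of $\ell_1,\ell_3,\dots,\ell_{4N-1}$. The \emph{truncated bootstrap gap}, denoted $\Delta_1^{\mathrm{LP},N}$ in \cite{ACHLT}, is
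\[
G_N=\inf\{\sigma:\ \text{some }f\in V_N\setminus\{0\}\text{ has }f(0)\ge0\text{ and }f\ge0\text{ on }[\sigma,\infty)\}.
\]
The infimum is attained by compactness, and a function attaining it is called \emph{optimal}. We have $G_N>n_0$, since otherwise \eqref{poisson} would give an optimal function infinitely many zeros.

Similarly, let $G_N^{\CE}$ be the infimum of those $\sigma$ for which some $H$ in the span of $\ell_0,\dots,\ell_{4N-1}$ satisfies
\[
H(0)=\widehat H(0)=1,\qquad\widehat H\ge0,\qquad H\le0\text{ on }[\sigma,\infty).
\]
The resulting Cohn--Elkies bound is $(G_N^{\CE}/n_0)^c$ times the density of the lattice. Taking $f=\widehat H-H$ shows that $G_N\le G_N^{\CE}$.

A \emph{solution of order $N$} is a finite sum $\mu=\sum_nd_n\delta_{\Delta_n}$, with $d_n>0$ and $n_0\le\Delta_1<\Delta_2<\cdots$, that satisfies the truncated crossing equations
\begin{equation}\label{cross}
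f(0)+\int f\,d\mu=0\qquad\text{for all }f\in V_N .
\end{equation}
Its \emph{spectrum} is the set of the $\Delta_n$. The spectra computed in \cite{ACHLT} have $N$ states and $\Delta_1=G_N$.

\subsection{Statement of the results}
\begin{theorem}\label{thm:rate}
Let $c=4$ or $c=12$. As $N\to\infty$,
\[
G_N-n_0=e^{-(4\sqrt\pi+o(1))\sqrt N},\qquad G_N^{\CE}-n_0=e^{-(4\sqrt\pi+o(1))\sqrt N}.
\]
After multiplication by a positive constant, every optimal function satisfies $\sup|f-b|\lee e^{-2\sqrt{\pi N}}$.
\end{theorem}

Let $\Phi$ be the inverse of $x\mapsto\int_0^x\varrho$. Integrating \eqref{rho} gives $\Phi(\alpha)=\alpha$ for $0\le\alpha\le2/\pi$, and
\begin{equation}\label{cycloid}
\Phi\Bigl(\frac2\pi(\phi+\cos\phi)\Bigr)=\frac2\pi(1+\sin\phi),\qquad0\le\phi\le\frac\pi2 .
\end{equation}

\begin{theorem}\label{thm:shape}
Let $c=4$ or $c=12$. For each $N$, let $Z_N=\{\Delta_1<\Delta_2<\cdots\}$ be one of the following:
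\begin{enumerate}
\item[(a)] the set of zeros in $[G_N,\infty)$ of an optimal function;
\item[(b)] the spectrum of a solution of order $N$ with $\Delta_1=G_N$;
\item[(c)] the spectrum of a solution of order $N$ with at most $N+o(N)$ states.
\end{enumerate}
Then $|Z_N|=N+o(N)$, and $N^{-1}\sum_n\delta_{\Delta_n/N}$ converges weakly to $\varrho(x)\,dx$. In particular,
\[
\Delta_n/N\to\Phi(\alpha)\qquad\text{whenever }n/N\to\alpha\in(0,1).
\]
In cases (a) and (b), for each $\eta>0$ there is $\gamma>0$ such that, for large $N$,
\[
|\Delta_n-(n+n_0-1)|\le e^{-\gamma\sqrt N}\qquad\text{for all }n\le(2/\pi-\eta)N.
\]
In case (b), also $|d_n-\theta_{n+n_0-1}|\le e^{-\gamma\sqrt N}$ in this range.
\end{theorem}

\begin{remark}
The numerical method of \cite{ACHLT} assumes that the optimal function has $N-1$ double roots, a pattern which can fail for $c=3/2$. Case (a) makes no such assumption, and it applies for every $N$. The existence of a limit shape with a transition at $2/\pi$ is the prediction of \cite{ACHLT}. We claim the proof, and no priority for the curve itself.
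\end{remark}

\subsection{Two approximation lemmas}
Hu and Yu \cite{HY} bound Hermite and Laguerre projection errors by a spatial and a frequency truncation error, with bandwidths that are fixed multiples of the square root of the degree. We need an estimate of this type with the exact bandwidth. We obtain it from the Bargmann transform \cite{Bar}, by the Cauchy-estimate method of \cite{JvE,Vem}. Put
\[
m_f(u)=\int_{\R^d}|f(x)|e^{-\pi|x-ue_1|^2}dx,\qquad u\in\R .
\]

\begin{lemma}\label{lem:band}
For a radial Schwartz function $f$ and $j\ge1$,
\begin{equation}\label{band}
|f_j|\le C\sqrt j\max_{u^2+v^2=2j/\pi}\min\{m_f(u),m_{\widehat f}(v)\}.
\end{equation}
In particular, $|f_j|\le C\sqrt j\sup|f|$. If $|f|,|\widehat f|\le Me^{-ar}$ with $0\le a\le2\pi$, then
\begin{equation}\label{coef}
|f_j|\le CM\sqrt j\,e^{-a\sqrt{j/\pi}}.
\end{equation}
\end{lemma}
\begin{proof}
For $\zeta\in\mathbb C$ let
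\[
\mathcal Bf(\zeta)=\int_{\R^d}f(x)\exp\bigl(2\pi x_1\zeta-\pi|x|^2-\pi\zeta^2/2\bigr)dx .
\]
Applying $\mathcal B$ to \eqref{gen} gives $\mathcal B\ell_j=2^{-c}(-\pi\zeta^2/2)^j/j!$. Hence
\[
\mathcal Bf(\zeta)=2^{-c}\sum_jf_j\frac{(-\pi\zeta^2/2)^j}{j!}=\mathcal B\widehat f(-i\zeta).
\]
For $\zeta=u+iv$, taking absolute values in the integrals for $\mathcal Bf(\zeta)$ and $\mathcal B\widehat f(-i\zeta)$ yields
\[
|\mathcal Bf(\zeta)|\le e^{\pi|\zeta|^2/2}\min\{m_f(u),m_{\widehat f}(v)\}.
\]
Cauchy's estimate on $\pi|\zeta|^2/2=j$ and Stirling's formula give \eqref{band}. For \eqref{coef}, note that $m_f(u),m_{\widehat f}(u)\le CMe^{-a|u|}$, and that $\max\{|u|,|v|\}\ge\sqrt{j/\pi}$ on the circle.
\end{proof}

Truncation can destroy the sign conditions, even far from the origin. The next lemma provides a function that restores them. For fixed $0<\eps\le1/10$, let $\Lambda$ be the least odd integer with $\Lambda\ge4(1-\eps)N$, and put
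\begin{equation}\label{params}
m=\lfloor4(1-2\eps)N\rfloor,\qquad s_*=\Lambda/\pi,\qquad\rho_m=\sqrt{m/\pi}.
\end{equation}

\begin{lemma}\label{lem:major}
There is $p\in V_N$ with $\sup|p|\le N^C$ such that $p\ge1$ on $[n_0,s_*]$ and
\[
p(s)\ge e^{3\eps^2N}|\ell_j(s)|\qquad\text{for }s\ge s_*,\ 0\le j\le m .
\]
\end{lemma}
The construction is carried out in Appendix~\ref{app:B}.

\subsection{The upper bound for the error}
\begin{proposition}\label{prop:upper}
We have $G_N^{\CE}-n_0\lee e^{-4\sqrt{\pi N}}$.
\end{proposition}
\begin{proof}
Fix $\eps$ and put $\eta=e^{-(2\pi-\eps)\rho_m}$. For $1\le\lambda\le1+1/N$, let $h_\lambda(s)=h(s/\lambda)$. Then $\widehat h_\lambda(s)=\lambda^c\widehat h(\lambda s)\ge0$, and $h_\lambda\le0$ on $[\lambda n_0,\infty)$.

By \eqref{decay}, both $h_\lambda$ and $\widehat h_\lambda$ are $O(e^{-(2\pi-\eps/2)r})$, uniformly in $\lambda$. By \eqref{coef} and \eqref{lag}, their coefficients are bounded, and each differs from its projection under $\Pi_m$ by at most $\eta$ on $[0,\infty)$. On $[s_*,\infty)$, Lemma~\ref{lem:major} bounds both projections by $CNe^{-3\eps^2N}p\le\eta p$. Consequently,
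\[
\Pi_mh_\lambda\le\eta p\ \text{ on }[\lambda n_0,\infty),\qquad\Pi_m\widehat h_\lambda\ge-\eta p\ \text{ on }[n_0,\infty).
\]

The function $K=(c+1)\ell_0+\ell_1=(2c+1-4\pi s)e^{-2\pi s}$ is negative on $[n_0,\infty)$, because $9<4\pi$ and $25<8\pi$. Its transform $\widehat K=(1+4\pi s)e^{-2\pi s}$ is positive. Choose $C_0$ such that $N^{C_0}\widehat K\ge1+\sup|p|$ on $[0,n_0]$, and set
\[
H=\Pi_mh_\lambda+\eta(N^{C_0}K-p),\qquad\text{so that}\qquad\widehat H=\Pi_m\widehat h_\lambda+\eta(N^{C_0}\widehat K+p).
\]
Then $H\le0$ on $[\lambda n_0,\infty)$, and $\widehat H\ge0$ everywhere. Also,
\[
H(0)=1+O(N^{C_0}\eta),\qquad\widehat H(0)=\lambda^c+O(N^{C_0}\eta).
\]
Take $\lambda=1+N^{C_0+1}\eta$, so that $\widehat H(0)>H(0)>0$. Since $K(0)>\widehat K(0)$, adding a positive multiple of $K$ makes these two values equal, and it preserves the sign conditions. Thus $G_N^{\CE}\le\lambda n_0$. As $\eps$ is arbitrary and $2\pi\sqrt{4N/\pi}=4\sqrt{\pi N}$, the claim follows.
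\end{proof}

\section{Estimates for optimal functions and spectra}\label{sec:est}
We first show that an optimal function is close to $b$, which limits both its accuracy and its number of zeros. We then bound the number of states of a solution from below. Duality connects the two estimates.

\subsection{Stability of optimal functions}
\begin{proposition}\label{prop:stab}
Fix $x_0>0$ and put $\rho=\sqrt{2x_0N}$. Suppose that $G_N-n_0\lee e^{-2\pi\rho}$ along a sequence of $N$. Then every optimal $f$, multiplied by a suitable positive constant, satisfies $\sup|f'|\le N^C$ and
\begin{equation}\label{stab}
|f^{(i)}(s)-b^{(i)}(s)|\lee e^{-\pi\rho-\pi\min\{r,\rho\}}.
\end{equation}
This holds for $i=0$ and $s\ge0$, and for $i=1,2$ and $s\ge\frac12$.
\end{proposition}
\begin{proof}
Normalize $f$ by $\max_j|f_j|=1$. By \eqref{lag} and Lemma~\ref{lem:band},
\begin{equation}\label{apriori}
|f^{(k)}|\le C_kN^{c+k},\qquad\sup|f|\ge N^{-C},\qquad|f|+|f'|\le CNe^{-2s}\quad(s\ge4N).
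\end{equation}
Put
\[
\delta=e^{-2\pi\rho},\qquad w(s)=\max\{e^{-2\pi r},\delta\},\qquad\kappa=\frac{f'(n_0)}{b'(n_0)},\qquad g=f-\kappa b,
\]
and let $M=1+\sup_{s\ge0}|g|/\sqrt{\delta w}$. Our aim is to show that $M\lee1$.

We record a consequence of \eqref{LK}. Suppose that $f$ or $g$ is bounded by $A\ge\delta$ on a unit interval in $[\frac12,\infty)$. By \eqref{apriori}, its first two derivatives there are at most $C_kN^C\delta^{-2/k}A$, for every $k\ge2$. Since $k$ is arbitrary, they are $\lee A$. Note also that $w$ varies by a bounded factor on each unit interval.

Since $f(G_N)\ge0$, we have $-f(n_0)\le(G_N-n_0)\sup|f'|\lee\delta$. All the other terms in \eqref{poisson} are nonnegative. Hence
\begin{equation}\label{values}
|f(n)|\lee\delta\qquad(n\ge n_0).
\end{equation}

By \eqref{decay}, $|\kappa b|\lee w$, and therefore $|f|\lee Mw$. It follows that $|f''|\lee Mw(n)$ on $J_n$. For $n>n_0$, the function $f$ is nonnegative on $J_n$. Taylor's formula at $n\pm t$ then gives
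\[
|f'(n)|\le\frac{f(n)}t+t\sup_{J_n}|f''|,\qquad0<t\le\tfrac12 .
\]
Taking $t=\frac12\sqrt{\delta/(Mw(n))}$, we obtain
\begin{equation}\label{slopes}
|f'(n)|\lee\sqrt{\delta Mw(n)}\qquad(n>n_0).
\end{equation}

Now apply \eqref{interp} to $g$. Its interpolation data are those of $f$, except that $g'(n_0)=0$. For $n\le4N$, use \eqref{values}, \eqref{slopes}, Lemma~\ref{lem:basis} and the inequality
\[
\sqrt{w(n)}\,e^{-\pi(r-r_n)_+}\le\sqrt{w(s)}.
\]
The terms with $n>4N$ contribute $O(e^{-N})$, by \eqref{apriori}. We conclude that $|g|\lee\sqrt{\delta Mw}$. Thus $M\lee\sqrt M$, that is, $M\lee1$.

In particular, $\sup|g|\lee\sqrt\delta$, so \eqref{apriori} forces $|\kappa|\ge N^{-C}$. Evaluation at $n_0+\frac12$ shows that $\kappa>0$. Dividing by $\kappa$ gives \eqref{stab} for $i=0$, and the consequence of \eqref{LK} recorded above gives the cases $i=1,2$.
\end{proof}

Fix $x<x_0$. By \eqref{stab} and \eqref{decay}, there is $\gamma>0$ such that
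\begin{equation}\label{relative}
|f^{(i)}-b^{(i)}|\le e^{-\gamma\sqrt N}\min\{1,\beta(s)\},\qquad n_0<s\le xN+2,\quad i=0,1,2.
\end{equation}
This has two consequences.

\smallskip\noindent\textbf{(Z1)} \emph{For $n_0\le n\le xN$, the function $f$ has at most one zero in $J_n\cap[G_N,\infty)$, and such a zero lies within $e^{-\gamma\sqrt N/2}$ of $n$.}

Indeed, $b\ge4\dist(s,\Z)^2\beta$, which gives the location. For $n>n_0$, the bounds on $\beta'/\beta$ and $\beta''/\beta$ show that $b''\ge\beta$ on a neighborhood of $n$ of fixed size. So $f$ is strictly convex and nonnegative there, and has at most one zero. Near $n_0$ we have $f'>0$.

\smallskip\noindent\textbf{(Z2)} \emph{For each integer $k$ with $2n_0\le k\le2xN$, there is $s_k\in(\frac k2,\frac{k+1}2)$ such that $(-1)^kf'(s_k)\ge e^{-C\sqrt N}$.}

This follows from \eqref{relative} and the mean value theorem, since $b$ vanishes at the integers $n\ge n_0$ and equals $\beta$ at the half-integers between them.

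\subsection{Distribution of zeros and proof of Theorem~\ref{thm:rate}}
The oscillation in (Z2) cannot continue beyond $2N/\pi$. If it reaches that point, it determines the distribution of all the zeros.

\begin{lemma}\label{lem:zeros}
Let $q_N(s)=P_N(s)e^{-2\pi s}$, where $P_N$ is a real polynomial of degree at most $4N$, and suppose that $\sup_{s\ge0}|q_N|\le e^{o(N)}$. Let $x_0\ge2/\pi$. Suppose that for every $x<x_0$ and all large $N$ there are points $s_k\in(\frac k2,\frac{k+1}2)$, $2n_0\le k\le2xN$, with $(-1)^kq_N(s_k)\ge e^{-o(N)}$.

Then $x_0=2/\pi$, and $N^{-1}\sum_{P_N(z)=0}\delta_{z/N}$ converges weakly to the measure $2\omega(x)\,dx$ on $(0,4/\pi)$, which has mass $4$. The same holds along any subsequence of $N$.
\end{lemma}
Appendix~\ref{app:C} contains the proof.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Proposition~\ref{prop:upper} gives the upper bounds. Suppose that the lower bound for $G_N$ fails. Then $G_N-n_0\le e^{-2\pi\sqrt{2x_0N}}$ along a subsequence, for some $x_0>2/\pi$. By Proposition~\ref{prop:stab} and (Z2), Lemma~\ref{lem:zeros} applies to $q_N=f'$. It gives $x_0=2/\pi$, a contradiction. The lower bound for $G_N^{\CE}$ follows from $G_N\le G_N^{\CE}$. The last assertion is Proposition~\ref{prop:stab} with $x_0=2/\pi$.
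\end{proof}

We can now count the zeros of an optimal function from above. Apply Proposition~\ref{prop:stab} and Lemma~\ref{lem:zeros} with $x_0=2/\pi$, and fix $x<2/\pi$. By (Z1), $f$ has at most $xN+O(1)$ zeros in $[G_N,xN]$. If $f$ has $k$ distinct zeros beyond $xN$, then positivity and Rolle's theorem give $2k-1$ zeros of $f'$ there. Hence $k\le N\int_x^\infty\omega+o(N)$. Letting $x\to2/\pi$, we obtain
\begin{equation}\label{count}
\#\{s\ge G_N:f(s)=0\}\le N+o(N).
\end{equation}

\subsection{The low-lying states of a solution}
Let $\mu$ be any solution of order $N$, and fix $\eps$ as in \eqref{params}. By \eqref{cross}, $\int p\,d\mu=-p(0)\le N^C$. Hence Lemma~\ref{lem:major} gives
\begin{equation}\label{mass}
\mu([n_0,s_*])\le N^C,\qquad\int_{s>s_*}|\ell_j|\,d\mu\le N^Ce^{-3\eps^2N}\quad(j\le m).
\end{equation}
Let $g$ be a radial Schwartz function with $\widehat g=-g$. Apply \eqref{cross} to $\Pi_mg$, and use \eqref{lag} and \eqref{mass}. This yields an approximate crossing equation for $g$:
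\begin{equation}\label{approx}
\Bigl|g(0)+\int_{[n_0,s_*]}g\,d\mu\Bigr|\le N^C\Bigl(\sum_{j>m}j^c|g_j|+e^{-3\eps^2N}\max_j|g_j|\Bigr).
\end{equation}

\begin{proposition}\label{prop:low}
For each $x<2/\pi$ there is $\gamma>0$ such that, for large $N$, every solution of order $N$ satisfies
\[
|\mu(J_n)-\theta_n|\le e^{-\gamma\sqrt N},\qquad\int_{J_n}(s-n)^2d\mu\le e^{-\gamma\sqrt N}\qquad(n_0\le n\le xN).
\]
\end{proposition}
\begin{proof}
Choose $\eps$ so small that $\rho_m-r_n\ge C^{-1}\sqrt N$ for $n\le xN$. Apply \eqref{approx} to $b$, using \eqref{coef} with $a$ arbitrarily close to $2\pi$. This gives $\int_{[n_0,s_*]}b\,d\mu\lee e^{-2\pi\rho_m}$. By the lower bound in \eqref{decay},
\begin{equation}\label{dist}
\int_{[n_0,s_*]}\dist(s,\Z)^2e^{-2\pi r}d\mu\lee e^{-2\pi\rho_m}.
\end{equation}
The second assertion follows.

Next apply \eqref{approx} to $A_n$. We have $A_n(0)=-\theta_n$ by \eqref{poisson}, and $|A_n|\le Cn^Ce^{\pi r_n}e^{-\pi r}$ by Lemma~\ref{lem:basis}. Hence \eqref{coef} gives
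\[
\Bigl|\int_{[n_0,s_*]}A_n\,d\mu-\theta_n\Bigr|\lee e^{-\pi(\rho_m-r_n)}.
\]
Lemma~\ref{lem:basis} and \eqref{LK} with $k=4$ show that $|A_n''|\le Cn^Ce^{-\frac\pi2(r-r_n)_+}$ for $s\ge\frac12$. Taylor's formula at the nearest integer gives
\[
|A_n-\mathbf 1_{J_n}|\le Cn^C\dist(s,\Z)^2e^{-\frac\pi2(r-r_n)_+},\qquad s\ge n_0 .
\]
Integrate this over $[n_0,s_*]$, using \eqref{dist} where $r\le\rho_m$ and \eqref{mass} where $r>\rho_m$. Both parts are $\lee e^{-\frac\pi2(\rho_m-r_n)}$. This proves the first assertion.
\end{proof}

\subsection{The high-lying states of a solution}
The next argument adapts the classical lower bound for the number of nodes of a positive quadrature rule, in which one tests against a square that vanishes at all the nodes. Here the Fourier transform of the square lies in the region controlled by Proposition~\ref{prop:low}.

\begin{proposition}\label{prop:high}
Let $2/\pi<x_-<x_+<4/\pi$. Every solution of order $N$ has at least $\bigl((x_+-x_-)\omega(x_+)-o(1)\bigr)N$ states in $(x_-N,x_+N)$.
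\end{proposition}
\begin{proof}
Let $k_0$ be the number of these states, and suppose that the claim fails along a subsequence. Then we can fix $0<\omega_0<\omega(x_+)<1$ and a closed interval $I\subset(x_-,x_+)$ such that $k_0\le\omega_0L$, where $L$ is the number of integers in $NI$.

Choose a trigonometric polynomial
\[
P(s)=\sum_{k=0}^{k_0}a_ke^{2\pi iks/L},\qquad\sum_k|a_k|^2=1,
\]
that vanishes at these $k_0$ states. Fix $\chi\in C_c^\infty((x_-,x_+))$ with $0\le\chi\le1$ and $\chi=1$ on $I$. Put $\varphi(s)=\chi(s/N)|P(s)|^2$. Then $\varphi$ vanishes on the support of $\mu$. On the other hand, since $k_0<L$, the discrete Parseval identity gives
\begin{equation}\label{parseval}
\int\varphi\,d\nu\ge\sum_{n\in NI\cap\Z}|P(n)|^2=L .
\end{equation}
We shall contradict \eqref{parseval}.

Fix $x_*$ with $\omega_0^2x_+<x_*<\omega(x_+)^2x_+=4/\pi-x_+$. Thus $x_*<2/\pi$ and $x_++x_*<4/\pi$. The function $\varphi$ is a sum of $O(N)$ terms $\chi(s/N)e^{2\pi i\vartheta s}$, with $|\vartheta|\le\omega_0$ and coefficients of modulus at most one. The Fourier transform of such a term at the point $\sqrt N\xi$ is
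\[
N^c\int_{\R^d}\chi(|y|^2/2)\,e^{2\pi iN(\vartheta|y|^2/2-y\cdot\xi)}dy .
\]
If $|\xi|^2/2\ge x_*$, then $|\vartheta y-\xi|\ge C^{-1}|\xi|$ on the support of the integrand. Repeated integration by parts gives
\begin{equation}\label{nonstat}
|\widehat\varphi(s)|\le C_As^{-A}\qquad\text{for }s\ge x_*N\text{ and every }A.
\end{equation}
Trivially, $|\varphi|$ and $|\widehat\varphi|$ are at most $N^C$ everywhere, and $|\widehat\varphi\,'|\le N^C$ for $s\ge\frac12$.

Choose $\eps,\eta>0$ so small that $m/\pi\ge(1+\eta)(x_++x_*)N$. If $j>m$ and $u^2+v^2=2j/\pi$, then
\[
\frac{u^2}2\ge\frac{x_+}{x_++x_*}\,\frac j\pi\ge(1+\eta)x_+N
\qquad\text{or}\qquad
\frac{v^2}2\ge\frac{x_*}{x_++x_*}\,\frac j\pi\ge(1+\eta)x_*N .
\]
In the first case $m_\varphi(u)=O(j^{-A})$, because $\varphi$ is supported in $s\le x_+N$. In the second case $m_{\widehat\varphi}(v)=O(j^{-A})$, by \eqref{nonstat}. Lemma~\ref{lem:band} therefore gives $\varphi_j=O(j^{-A})$ for $j>m$ and every $A$. It also gives $|\varphi_j|\le N^C$ for $1\le j\le m$.

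Apply \eqref{approx} and \eqref{poisson} to $g=\varphi-\widehat\varphi$, and subtract. Since $\varphi$ vanishes on the support of $\mu$, we get
\[
\int\varphi\,d\nu=\int\widehat\varphi\,d\nu-\int_{[n_0,s_*]}\widehat\varphi\,d\mu+o(1).
\]
By \eqref{nonstat} and \eqref{mass}, the cells $J_n$ with $n>x_*N+1$ contribute $o(1)$ to the right-hand side. Each remaining cell contributes at most
\[
N^C\Bigl(|\mu(J_n)-\theta_n|+\int_{J_n}|s-n|\,d\mu\Bigr)\le N^Ce^{-\gamma\sqrt N/2},
\]
by Proposition~\ref{prop:low} and the Cauchy--Schwarz inequality. Thus $\int\varphi\,d\nu=o(1)$, contrary to \eqref{parseval}.
\end{proof}

Proposition~\ref{prop:low} places a state in each cell $J_n$ with $n_0\le n\le xN$, for any $x<2/\pi$. Above $2/\pi$, we apply Proposition~\ref{prop:high} on the pieces of a fine partition. Hence, for every open interval $I$ and every sequence of solutions,
\begin{equation}\label{lower}
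\liminf_{N\to\infty}\frac1N\#\{n:\Delta_n/N\in I\}\ge\int_I\varrho(x)\,dx .
\end{equation}

\subsection{Duality and proof of Theorem~\ref{thm:shape}}
The following is a standard duality argument; compare \cite{AHT,ACHLT}. We lower the order by one to dispose of a possible state at infinity.

\begin{lemma}\label{lem:dual}
Let $f\in V_N$ be optimal. There is a solution of order $N-1$ supported on zeros of $f$ in $[G_N,\infty)$.
\end{lemma}
\begin{proof}
For $g\in V_N$, the function $\widetilde g(s)=g(s)e^{2\pi s}(1+s)^{1-4N}$ is continuous on the compact set $\{0\}\cup[G_N,\infty]$. No $\widetilde g$ is strictly positive on this set, since otherwise $G_N$ could be lowered. By the separation theorem and Carath\'eodory's theorem, a finitely supported probability measure on this set annihilates every $\widetilde g$. Testing with $f$ shows that it is supported on zeros of $\widetilde f$.

Its mass at $0$ is positive. Otherwise, testing with $-\ell_1$, which is positive on $[n_0,\infty)$, would force all the mass to lie at $\infty$. It would then fail to annihilate $\widetilde\ell_{4N-1}$.

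Finally, $\widetilde g(\infty)=0$ for $g\in V_{N-1}$. Discarding the mass at $\infty$, absorbing the factor $e^{2\pi s}(1+s)^{1-4N}$ and dividing by the mass at $0$ gives the required solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
In each case, $Z_N$ contains the spectrum of a solution of order $N$ or $N-1$. In case (a) this is Lemma~\ref{lem:dual}. Hence \eqref{lower} holds for $Z_N$.

In each case we also have $|Z_N|\le N+o(N)$. In case (a) this is \eqref{count}, and in case (c) it is the hypothesis. In case (b), every term of \eqref{cross} is nonnegative when $f$ is optimal. So $Z_N$ consists of zeros of $f$, and \eqref{count} applies again.

Since $\int\varrho=1$, the lower bounds \eqref{lower} and the bound on the total mass imply weak convergence. The quantiles converge because $\varrho>0$ on $(0,4/\pi)$.

Finally, consider cases (a) and (b), and fix $x<2/\pi$. Each cell $J_n$ with $n_0\le n\le xN$ contains at least one point of $Z_N$, by Proposition~\ref{prop:low}, and at most one, by (Z1). The estimates for $\Delta_n$ and $d_n$ now follow from (Z1) and Proposition~\ref{prop:low}.
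\end{proof}

\section{Comparison with computations and discussion}\label{sec:num}
\subsection{The empirical root locations of Cohn and Miller}
Cohn and Miller \cite{CM} leave the first two thirds of their forced roots at lattice lengths and displace the others quadratically. In our variables, their choice corresponds to the curve
\[
\Phi_{\mathrm{CM}}(\alpha)=\alpha+\tfrac94\bigl(\alpha-\tfrac23\bigr)_+^2 .
\]
It was motivated by optimized roots and by the spacing of large zeros of orthogonal polynomials. Table~\ref{tab} shows that it is close to the exact curve. Their empirical constants $2/3$ and $5/4$ approximate $2/\pi$ and $4/\pi$. Our results concern optimized functions, and they do not decide whether the explicit sequence of \cite{CM} converges.

\begin{table}[h]
\centering
\caption{The limit shape and the prescription of Cohn and Miller.}\label{tab}
\begin{tabular}{lccccc}
\toprule
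$\alpha$&$0.6$&$0.7$&$0.8$&$0.9$&$1$\\
\midrule
$\Phi(\alpha)$&$0.6000$&$0.7034$&$0.8259$&$0.9823$&$1.2732$\\
$\Phi_{\mathrm{CM}}(\alpha)$&$0.6000$&$0.7025$&$0.8400$&$1.0225$&$1.2500$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{The cost of additional digits}
By Theorem~\ref{thm:rate}, the least polynomial degree that gives error $\delta$ is asymptotic to $(\log\delta)^2/(4\pi)$. The lower-order terms still matter at practical degrees. For example, $e^{-4\sqrt{\pi N}}\approx2\times10^{-44}$ at the degree used in \cite{CK}, where the reported error is $1.65\times10^{-30}$. We have not determined these lower-order terms.

\subsection{Other central charges}
Lemmas~\ref{lem:band}, \ref{lem:major} and \ref{lem:zeros} use little that is special to our two dimensions. The essential inputs are the magic function and the interpolation formula. The Cohn--Elkies bound is also sharp in dimension $1$ and, by the recent preprint \cite{OAI}, in dimension $2$. In those dimensions the squared lattice lengths have density zero, and our argument does not apply.

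\section{Conclusions}\label{sec:end}
For $c=4$ and $c=12$, we have determined the root-exponential convergence rate of the truncated spinless modular bootstrap and of the truncated Cohn--Elkies bound, and the limit shape of the bootstrap spectrum. Both are governed by the point $\Delta=2N/\pi$, where the magic function exhausts the bandwidth of the Laguerre space. States below this point approximate the lattice, while the density of those above it is set by the truncation. The limit law for general $c$ and the position of the largest state remain open.

\appendix
\section{Proof of Lemma~\ref{lem:basis}}\label{app:A}
We use the generating function of the basis, as in \cite{CKMRV2}, and a reduction to the fundamental domain of the kind used for growth estimates in \cite{RV}. Fix $s\ge1$ and put $\eps_s=\sqrt s\,e^{-2\pi\sqrt{2s}}$. For $\tau$ in the upper half-plane, write $y=\im\tau$ and $q=e^{2\pi i\tau}$. We use the slash action of weight $c$:
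\[
(F|T)(\tau)=F(\tau+1),\qquad(F|S)(\tau)=\tau^{-c}F(-1/\tau).
\]

\medskip\noindent\emph{Step 1: functional equations.} Define
\[
A(\tau)=\sum_{n\ge n_0}A_n(s)q^n,\qquad D(\tau)=2\pi i\sum_{n\ge n_0}B_n(s)q^n,\qquad F=A+\tau D,\qquad Q=D|S .
\]
Let $e(\tau)=e^{2\pi is\tau}$ and $E=e-e|S$. Since $4\mid c$, the function $E$ is a $-1$ eigenfunction of the variable $s$. Applying \eqref{interp} to it gives $F-F|S=E$. Thus
\begin{equation}\label{fe}
\begin{aligned}
F|S&=F-E,&D|S&=Q,&Q|S&=D,\\
F|T&=F+D,&D|T&=D,&Q|T&=-Q-D+R,
\end{aligned}
\end{equation}
where $R=E|T-E-E|T^{-1}S$. To check the last equation, write $Q=F|TS-F|S$ and use $TST=\pm ST^{-1}S$. This gives
\[
Q|T=(F-E)|T^{-1}S-(F-E)|T=(F-E-Q-E|T^{-1}S)-(F+D-E|T).
\]
The function $Y=Q+D/2$ therefore satisfies $Y(\tau+1)+Y(\tau)=R(\tau)$. Expanding the six terms of $R$, we find
\begin{equation}\label{R}
|R(\tau)|\le2\sum_{z\in\{1,\tau,\tau+1\}}|z|^{-c}e^{-2\pi sy/|z|^2}.
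\end{equation}
Write $v=(F,D,Q)$ and $|v|=|F|+|D|+|Q|$.

\medskip\noindent\emph{Step 2: a bound near the cusp.} Let $M(s)$ be the maximum of $|v|$ on the segment $|\re\tau|\le\frac32$, $y=\frac14$. Let $\Omega=\{|\re\tau|\le1,\ y\ge\frac12\}$. Schwarz's lemma in the variable $q$ gives
\begin{equation}\label{schwarz}
|A|+|D|\le CM(s)e^{-2\pi n_0y}\qquad(y\ge\tfrac14).
\end{equation}

For $\tau\in\Omega$, integrate $\pi Y(z)/\sin\pi(z-\tau)$ around the half-strip $|\re(z-\tau)|\le\frac12$, $\im z\ge\frac14$. There is no contribution from infinity, because the polynomial growth of $B_n(s)$ in $n$ makes $Y$ grow at most polynomially there. The two vertical sides combine into an integral of $R$ along the left side. On that side, \eqref{R} gives $|R(z)|\le Ce^{-2\pi s/(t+9)}$, where $t=\im z$. Hence
\[
|Y(\tau)|\le CM(s)e^{-\pi y}+C\int_{1/4}^\infty e^{-2\pi s/(t+9)}e^{-\pi|t-y|}dt .
\]
Now $e^{-\pi|t-y|}\le e^{\pi y}e^{-\pi t}$ and $2\pi s/(t+9)+\pi t\ge2\pi\sqrt{2s}-9\pi$. Splitting the integral at $t=2\sqrt{2s}$, we conclude that
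\begin{equation}\label{cusp}
|v(\tau)|\le CM(s)e^{-\pi y}+C\eps_se^{\pi y}\qquad(\tau\in\Omega).
\end{equation}

\medskip\noindent\emph{Step 3: $M(s)\le C\eps_s$.} The function $M$ is bounded, so if this fails, then $M(s)/\eps_s\to\infty$ along a sequence $s\to\infty$. On compact sets, $E$ and $R$ are $O(e^{-s/C})=o(\eps_s)$. By \eqref{fe} and \eqref{cusp}, the functions $v/M(s)$ are locally uniformly bounded in the upper half-plane. A subsequence converges to a nonzero holomorphic triple, again denoted $(F,D,Q)$. It satisfies \eqref{fe} with $E=R=0$. By \eqref{schwarz} and \eqref{cusp}, on $\Omega$ we have
\[
F=O(ye^{-2\pi n_0y}),\qquad D=O(e^{-2\pi n_0y}),\qquad Q=O(e^{-\pi y}).
\]

Let $W=D\,\partial_\tau Q-Q\,\partial_\tau D$. It has weight $2c+2$ and changes sign under $S$ and $T$. Thus $W^2$ is a modular form for $\mathrm{SL}_2(\Z)$ of weight $4c+4$, vanishing at infinity to order at least $2n_0+1$. In both of our cases $2n_0+1>(4c+4)/12$, so $W=0$ by the valence formula.

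If $D\ne0$, then $Q=\kappa D$ for a constant $\kappa$. The equation for $Q|T$ gives $\kappa=-\frac12$, while the equations for $S$ give $\kappa^2=1$. Therefore $D=Q=0$. Then $F$ is a modular form of weight $c$ vanishing to order at least $n_0>c/12$, so $F=0$. This contradiction proves the claim. By \eqref{cusp},
\begin{equation}\label{cusp2}
|v(\tau)|\le C\eps_se^{\pi y}\qquad(\tau\in\Omega).
\end{equation}

\medskip\noindent\emph{Step 4: a bound near the real axis.} Let $|\re\tau_0|\le\frac12$ and $y=\im\tau_0\le\frac12$. As long as $y_i=\im\tau_i\le\frac12$, put $\tau_{i+1}=-1/\tau_i-k_i$, where $k_i\in\Z$ is chosen so that $|\re\tau_{i+1}|\le\frac12$. Since $|\tau_i|^2\le\frac12$, the height at least doubles at each step. The process stops after $L=O(\log(1/y))$ steps, with
\[
\tau_L\in\Omega,\qquad y_L\le1/y,\qquad\prod_{i<L}|\tau_i|^{-2}=y_L/y\le y^{-2},\qquad|k_i|\le2/|\tau_i|.
\]

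Each point $z=\tau_{i+1}+k$, with $k$ an integer between $0$ and $k_i$, satisfies $y\le|z|\le1/|\tau_i|$. Hence $\im z\ge y$ and $\im z/|z|^2\ge y_i\ge y$. By \eqref{R}, every value of $R$ that occurs in passing from $\tau_{i+1}$ to $-1/\tau_i$ is at most $6y^{-c}e^{-2\pi sy}$. Also $|E(\tau_i)|\le2|\tau_i|^{-c}e^{-2\pi sy}$. Equations \eqref{fe} now give
\[
|v(\tau_i)|\le C|\tau_i|^{-c-1}\bigl(|v(\tau_{i+1})|+y^{-c}e^{-2\pi sy}\bigr).
\]
Iterate this inequality, and use \eqref{cusp2} together with $2\pi sy+\pi/y\ge2\pi\sqrt{2s}$. The result is
\[
|v(\tau_0)|\le Cy^{-C}\eps_se^{\pi/y}.
\]

\medskip\noindent\emph{Step 5: the coefficients.} Compute the Fourier coefficients of $A=F-\tau D$ and of $D$ at the height $y=\min\{\frac12,(2n)^{-1/2}\}$. We obtain
\[
|A_n(s)|+|B_n(s)|\le Cn^C\sqrt s\,e^{-2\pi(r-r_n)}.
\]
For $s\ge n$ we have $\sqrt s\,e^{-\pi(r-r_n)}\le C\sqrt n$, which proves the lemma in this range. For $s\le n$, the lemma is the uniform polynomial bound stated after \eqref{interp}. \qed

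\section{Proof of Lemma~\ref{lem:major}}\label{app:B}
In this appendix, $n=4N$ and $t=4\pi s$, so that $s=s_*$ corresponds to $t=4\Lambda$. For integers $1\le\lambda\le\Lambda$, put
\[
R_\lambda=e^{-\lambda}\sum_{j\ge0}\frac{(-\lambda)^j}{\Gamma(j+c)}\,\ell_j .
\]
The Bessel generating function \cite[(5.1.16)]{Sz} gives
\[
R_\lambda=e^{-2\lambda-t/2}\,\frac{I_{c-1}(2\sqrt{\lambda t})}{(\lambda t)^{(c-1)/2}},\qquad
\widehat R_\lambda=e^{-t/2}\,\frac{J_{c-1}(2\sqrt{\lambda t})}{(\lambda t)^{(c-1)/2}},
\]
where $I_{c-1}$ and $J_{c-1}$ are the Bessel functions. Consequently,
\begin{equation}\label{ring}
R_\lambda\ge N^{-C}e^{-(\sqrt t-2\sqrt\lambda)^2/2}\quad(t\le4n+2c),\qquad|\widehat R_\lambda|\le e^{-t/2}.
\end{equation}
Define
\[
p_0=-\Lambda\ell_1+\sum_{\lambda=1}^\Lambda\Pi_{n-1}(R_\lambda-\widehat R_\lambda)\in V_N .
\]
This is a combination of the functions $-\ell_j$, $j$ odd, with positive coefficients of size $O(N)$. In particular, $\sup|p_0|\le N^C$.

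\medskip\noindent\emph{Lower bounds for $t\le4n+2c$.} Put $x=\sqrt{\Lambda/n}$. Since $|\ell_j|\le\Gamma(j+c)/j!$, the terms removed from $R_\lambda-\widehat R_\lambda$ by $\Pi_{n-1}$ are bounded by twice a Poisson tail. Chernoff's bound gives
\[
e^{-\lambda}\sum_{j\ge n}\frac{\lambda^j}{j!}\le e^{-nH_1},\qquad H_1=-2\log x-1+x^2\qquad(\lambda\le\Lambda).
\]
On $[n_0,\infty)$ we have $-\ell_1=(t-c)e^{-t/2}\ge e^{-t/2}$. Hence
\[
p_0\ge\sum_{\lambda=1}^\Lambda R_\lambda-2\Lambda e^{-nH_1}\qquad(s\ge n_0).
\]
If $n_0\le s\le s_*$, the term with $\lambda=\lceil t/4\rceil$ and \eqref{ring} give $p_0\ge N^{-C}$.

If $4\Lambda\le t\le4n+2c$, then $R_\Lambda\ge N^{-C}e^{-nH_2}$ with $H_2=2(1-x)^2$. The difference $H_1-H_2$ vanishes at $x=1$ and has derivative $-2(1-x)^2/x$. It is therefore bounded below by a positive constant depending on $\eps$. Also $H_2\le0.61\eps^2$, since $\eps\le1/10$. Thus
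\begin{equation}\label{middle}
p_0\ge N^{-C}e^{-0.61\eps^2n}\qquad(4\Lambda\le t\le4n+2c).
\end{equation}

\medskip\noindent\emph{Comparison with low degrees.} The functions $y_k=(-1)^k\ell_k$ satisfy
\[
(k+1)y_{k+1}=(t-2k-c)y_k-(k+c-1)y_{k-1},\qquad y_{-1}=0 .
\]
By induction, whenever $t\ge4k+2c$, we have $0<y_0\le\dots\le y_{k+1}$ and
\begin{equation}\label{ratio}
y_{k+1}\ge\Bigl(1+\frac{t-4k-2c}{k+1}\Bigr)y_k .
\end{equation}
Let $k_*=\Lambda-c$, which is odd. We have $k_*-m=\eps n+O(1)$. For $t\ge4\Lambda$ and $j\le m$, \eqref{ratio} and the inequality $\log(1+u)\ge3u/4$ on $[0,\frac12]$ give
\begin{equation}\label{compare}
|\ell_{k_*}|\ge|\ell_j|\prod_{i=1}^{k_*-m}\Bigl(1+\frac{4i}n\Bigr)\ge C^{-1}e^{1.5\eps^2n}|\ell_j| .
\end{equation}

For $4\Lambda\le t\le4n+2c$, \eqref{middle} and \eqref{lag} show that $p_0\ge N^{-C}e^{-0.61\eps^2n}|\ell_{k_*}|$. For $t\ge4n+2c$, every term of $p_0$ is positive. Keeping only the term with $\lambda=j=k_*$ gives $p_0\ge N^{-C}|\ell_{k_*}|$.

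In both ranges, \eqref{compare} yields $p_0\ge N^{-C}e^{0.89\eps^2n}|\ell_j|$ for $j\le m$. Since $0.89n>3N$, we may take $p$ to be $p_0$ multiplied by a sufficiently large fixed power of $N$. \qed

\section{Proof of Lemma~\ref{lem:zeros}}\label{app:C}
We use standard tools of weighted potential theory; see \cite{ST}. Let $\sigma=2\omega(x)\,dx$, a multiple of the Marchenko--Pastur law. It has mass $4$ and Stieltjes transform $2\pi\bigl(1-\sqrt{1-4/(\pi z)}\bigr)$. Hence, for a suitable constant, the continuous function
\[
U(z)=\int\log|z-x|\,d\sigma(x)+\text{const}
\]
equals $2\pi x$ on $[0,4/\pi]$.

Let $u_N(z)=N^{-1}\log|P_N(Nz)|$. On $[0,4/\pi]$ we have $u_N\le U+o(1)$. Since $\deg P_N\le4N$, the maximum principle extends this inequality to $\mathbb C$. The hypothesis provides, for each $x\in(0,x_0)$, points $x_N\to x$ with $u_N(x_N)\ge2\pi x-o(1)$.

By compactness of subharmonic functions and Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, every subsequence has a further subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function $u$. This limit satisfies $u(\bar z)=u(z)$ and $u\le U$. Moreover, $u=U$ on $I=(0,\min\{x_0,4/\pi\})$. Its Riesz measure $\sigma_u$ is the vague limit of the normalized zero counting measures. The sign changes of $q_N$ show that $\sigma_u\ge2\,dx$ on $I$.

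Let $x\in I$, and suppose that $u\le U-\kappa|\im z|$ near $x$ for some $\kappa\ge0$. Apply Jensen's formula on the circle of small radius $t$ about $x$. The mean of $u$ on this circle exceeds $u(x)$ by at least $4t$. The mean of $U$ exceeds $U(x)=u(x)$ by $4\omega(x)t+o(t)$. The mean of $|\im z|$ is $2t/\pi$. Letting $t\to0$, we obtain
\begin{equation}\label{jensen}
\omega(x)\ge1+\frac\kappa{2\pi}.
\end{equation}
We may always take $\kappa=0$. Since $\omega(x)<1$ for $x>2/\pi$, this proves that $x_0=2/\pi$.

Suppose now that $u\not\equiv U$. Then $U-u$ is a positive superharmonic function in the upper half-plane. By the minimum principle, outside the disc $|z-2i|\le\frac12$ it dominates a positive multiple of the Green function $\log|(z+2i)/(z-2i)|$. By symmetry, there is therefore $\kappa>0$ such that $u\le U-\kappa|\im z|$ for $|z-2/\pi|\le\frac12$. Letting $x$ increase to $2/\pi$ in \eqref{jensen} contradicts $\omega(2/\pi)=1$.

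Thus $u=U$ for every subsequential limit, and the normalized zero counting measures converge vaguely to $\sigma$. Their masses are at most $4=\sigma(\mathbb C)$, so the convergence is weak. \qed

\begin{thebibliography}{99}
\bibitem{ACHLT} N. Afkhami-Jeddi, H. Cohn, T. Hartman, D. de Laat and A. Tajdini, High-dimensional sphere packing and the modular bootstrap, \emph{J. High Energy Phys.} 2020, no.~12, 066.
\bibitem{AHT} N. Afkhami-Jeddi, T. Hartman and A. Tajdini, Fast conformal bootstrap and constraints on 3d gravity, arXiv:1903.06272.
\bibitem{Bar} V. Bargmann, On a Hilbert space of analytic functions and an associated integral transform I, \emph{Comm. Pure Appl. Math.} 14 (1961), 187--214.
\bibitem{BBRSS} D. Berghaus, A. Bondarenko, D. Radchenko, K. Seip and Q. Sun, The basis functions of Fourier interpolation, arXiv:2512.18677.
\bibitem{CDG} H. Cohn, D. Dong and F. Gon\c calves, Sign uncertainty principles and low-degree polynomials, \emph{Proc. Amer. Math. Soc. Ser. B} 11 (2024).
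\bibitem{CE} H. Cohn and N. Elkies, New upper bounds on sphere packings I, \emph{Ann. of Math.} 157 (2003), 689--714.
\bibitem{CK} H. Cohn and A. Kumar, Optimality and uniqueness of the Leech lattice among lattices, \emph{Ann. of Math.} 170 (2009), 1003--1050.
\bibitem{CKMRV1} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, The sphere packing problem in dimension 24, \emph{Ann. of Math.} 185 (2017), 1017--1033.
\bibitem{CKMRV2} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, \emph{Ann. of Math.} 196 (2022), 983--1082.
\bibitem{CM} H. Cohn and S. D. Miller, Some properties of optimal functions for sphere packing in dimensions 8 and 24, arXiv:1603.04759.
\bibitem{HMR} T. Hartman, D. Maz\'a\v c and L. Rastelli, Sphere packing and quantum gravity, arXiv:1905.01319.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.
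\bibitem{HY} H. Hu and H. Yu, Scaling optimized spectral approximations on unbounded domains: the generalized Hermite and Laguerre methods, arXiv:2602.03083.
\bibitem{JvE} A. J. E. M. Janssen and S. J. L. van Eijndhoven, Spaces of type $W$, growth of Hermite coefficients, Wigner distribution, and Bargmann transform, \emph{J. Math. Anal. Appl.} 152 (1990), 368--390.
\bibitem{OAI} OpenAI, A sharp Fourier certificate for planar circle packing, preprint, September 2026.
\bibitem{RV} D. Radchenko and M. Viazovska, Fourier interpolation on the real line, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 129 (2019), 51--81.
\bibitem{RS} J. P. G. Ramos and M. Sousa, Perturbed interpolation formulae and applications, arXiv:2005.10337.
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.
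\bibitem{Vem} M. K. Vemuri, Hermite expansions and Hardy's theorem, arXiv:0801.2234.
\bibitem{V} M. Viazovska, The sphere packing problem in dimension 8, \emph{Ann. of Math.} 185 (2017), 991--1015.
\end{thebibliography}
\end{document}
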